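\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem*{IntroTheorem}{Theorem}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\newcommand{\parag}[1]{\subsection{#1}\textbf{---}\;}
\newcommand{\parref}[1]{{\bf\ref{#1}}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\chr}{char}

\title{Unirationality of hypersurfaces with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Every integral hypersurface of degree \(d\), regardless of its dimension, its
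singularities, and the characteristic, is dominated by the product of a
projective space with a variety of dimension at most \((4d)^{2^{d-1}}\). In
characteristic \(0\), it is unirational if and only if a general linear section
of dimension depending only on \(d\) is. For a general hypersurface of degree
\(d \geq 20\) in projective \(n\)-space, the same methods give unirationality
once \(n \geq 2^{3^{d/2}/2}\).
\end{abstract}
\maketitle

\section*{Introduction}
Fix a degree \(d\) and an algebraically closed field \(\kk\). Morin proved in
\cite{Morin} that a general hypersurface \(X \subset \PP^n\) of degree \(d\) is
unirational when \(n\) is large, and Predonzan did the same for complete
intersections in \cite{Predonzan}; see also \cite{PS, Ramero}. In characteristic
\(0\), Harris, Mazur, and Pandharipande replaced generality by smoothness in
\cite{HMP}, and Beheshti and Riedl showed in \cite{BR} that \(n \geq 2^{d!}\)
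then suffices. For general \(X\), the best bound in the literature is due to
Cheng, who uses highly tangent lines in \cite{Cheng} to obtain unirationality for
\(d \geq 6\) and \(n \geq 2^{(d-1)2^{d-5}}\).

Each of these statements needs a hypothesis on \(X\), since a cone over a smooth
plane cubic is not unirational in any dimension. The aim here is to treat all
hypersurfaces, by showing that whatever obstructs unirationality lives in
bounded dimension. The bound for general hypersurfaces is lowered along the way.

\begin{IntroTheorem}
Let \(X \subset \PP^n\) be an integral hypersurface of degree \(d\) over \(\kk\).
\begin{enumerate}
\item[(i)] There is a dominant rational map \(Y \times \PP^m \dashrightarrow X\)
for some \(m\) and some variety \(Y\) with \(\dim Y \leq (4d)^{2^{d-1}}\).
\item[(ii)] There is an integer \(\ell(d)\) such that, if \(\chr\kk = 0\) and
\(n \geq \ell(d)\), then \(X\) is unirational if and only if its section by a
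general \(\ell(d)\)-plane is unirational.
\item[(iii)] Let \(d \geq 20\). Then \(X\) is unirational if it is general and
\(n \geq 2^{3^{d/2}/2}\), or if \(\chr\kk = 0\) and
\(n - \dim\Sing X \geq 2^{3^{d/2}/2}\).
\end{enumerate}
\end{IntroTheorem}

Here \(\dim\varnothing = -1\). Part (i) is \parref{bounded-base}, part (ii)
follows from \parref{lefschetz}, and part (iii) combines \parref{general} with
\parref{estimate}. That estimate is smaller than the bound of \cite{Cheng} for
every \(d \geq 12\). By general projection, (i) applies to any projective variety
of degree \(d\). Its proof also shows that every point of \(X\) lies on a
unirational subvariety of codimension at most \((4d)^{2^{d-1}}\).

The closest earlier result on very singular hypersurfaces is the transfer
principle of Erman and Riedl \cite[Theorem 1.1]{ER}: over \(\mathbf{C}\), if
\(F\) defines a unirational hypersurface, then so does \(F(g_0,\ldots,g_c)\)
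when the \(g_i\) are forms of one degree whose intersection is a complete
intersection, smooth in high codimension. Part (ii) comes from extending this to
forms of different degrees and combining it with work of Ananyan and Hochster
\cite{AH}. Part (i) is a geometric counterpart of Brauer's theorem on forms
\cite{Brauer}, of its quantitative version by Wooley \cite{Wooley}, and of the
theorem of Bik, Draisma, and Snowden \cite{BDS} that, over an infinite field,
the solutions in Brauer's theorem have closure of bounded codimension.

Two constructions are used. The first, in \S\parref{section-construction},
solves \(N\) equations of degree \(D\) at once by translating along an
\(N\)-dimensional space on which they are linear. This costs about \(N^3\)
auxiliary equations of degree \(D-2\), and more of lower degree, whence the
exponent \(3^{d/2}\). For \(N = 1\) the step is the residual point map of
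\cite[1.1]{Cheng}, and the use of linear spaces goes back to Morin and Predonzan.
The second construction, in \S\parref{section-singular}, adapts Brauer's
diagonalization. Either an equation splits off a Fermat form, which can then be
used to solve it, or it vanishes wherever the other equations and certain forms
of lower degree do. This dichotomy requires nothing of the singularities.

The result falls short of what one would most like, namely a bound for general
hypersurfaces that is singly exponential or polynomial in \(d\). No such bound is
proved here, and \(\ell(d)\) is not made explicit. In the other direction, cones
over smooth hypersurfaces in \(\PP^{d-1}\) show that the bound in (i) cannot be
less than \(d-2\) in characteristic \(0\). Unirationality in (iii) cannot be
replaced by rationality: by \cite{Hotchkiss}, a very general complex hypersurface
of degree at least \(5\) is stably irrational in every positive dimension.

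\section{Unirationality construction}\label{section-construction}
This section parameterizes the fibres of a system of forms, with the conclusions
stated in \parref{parameterization} and \parref{general}. Throughout, varieties
are integral, \(V\) is a finite-dimensional vector space over \(\kk\), and
\(g = (g_1,\ldots,g_c) \colon V \to \Aff^c\) consists of forms of degrees
\(\dd = (d_1,\ldots,d_c)\) with \(1 \leq d_i \leq d\).

\parag{Terms}\label{terms}
Given vectors \(v = (v_t)\) in \(V\) indexed by a finite set of variables \(t\),
expand
\[
g_i\Big(x + \sum\nolimits_t t\,v_t\Big) = \sum\nolimits_\mu g_{i,\mu}(x;v)\,\mu
\]
over monomials \(\mu\). Call a pair \(\epsilon = (i,\mu)\) a \emph{term}, and set
\(\deg\epsilon := d_i - |\mu|\), where \(|\mu|\) is the degree of \(\mu\). Then
\(g_\epsilon\) is a form of degree \(\deg\epsilon\) in \(x\), and is zero if this
is negative. For a monomial \(\nu\), write \(\epsilon\nu := (i,\mu\nu)\). If
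\(\mu\) involves no variable from a set \(T\), then for \(a \in \kk^T\),
\begin{equation}\label{taylor}
g_\epsilon\Big(x + \sum\nolimits_{t \in T} a_t v_t;\, v\Big)
= \sum\nolimits_\nu g_{\epsilon\nu}(x;v)\,\nu(a),
\tag{$\star$}
\end{equation}
where \(\nu\) ranges over the monomials in \(T\).

\parag{Conditions}\label{conditions}
Define sets \(\cE_D\) of terms of degree at most \(D\) by descending induction,
starting from \(\cE_d := \{(i,1) : 1 \leq i \leq c\}\). Given \(\cE_D\) with
\(D \geq 1\), let \(E_D \subseteq \cE_D\) consist of the terms of degree exactly
\(D\), introduce new variables \(T_D := \{t_\epsilon : \epsilon \in E_D\}\), and
set
\begin{align*}
\cN_D & := \{\epsilon\nu : \epsilon \in \cE_D,\;
\nu \neq 1 \text{ a monomial in } T_D,\; 0 \leq \deg\epsilon\nu \leq D-2\}, \\
\cE_{D-1} & := (\cE_D \setminus E_D) \cup \cN_D.
\end{align*}
Thus the only products \(\epsilon\nu\) of nonnegative degree with \(\nu \neq 1\)
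that are omitted from \(\cN_D\) are the \(\epsilon t\) with \(\epsilon \in E_D\)
and \(t \in T_D\). Note that \(\cN_1 = \varnothing\).

Members of the sets \(\cE_D\) are called \emph{conditions}, and \(\cE_0\) is the
set of all conditions of degree \(0\). For \(y \in \Aff^c\), put
\(y_\epsilon := y_i\) if \(\epsilon = (i,1)\), and \(y_\epsilon := 0\) for every
other condition. Given \(y\) and vectors \(v_t\) for
\(t \in T_1 \cup \cdots \cup T_d\), say that \(x \in V\) \emph{satisfies}
\(\epsilon\) if \(g_\epsilon(x;v) = y_\epsilon\). The sets are arranged so that
passing from \(\cE_{D-1}\) to \(\cE_D\) is linear algebra:

\begin{Lemma}\label{step}
Suppose that \(x\) satisfies all conditions in \(\cE_{D-1}\) and that the square
matrix \(J_D(x;v) := (g_{\epsilon t}(x;v))_{\epsilon \in E_D,\, t \in T_D}\) is
invertible. Set
\[
a := J_D(x;v)^{-1}\big(y_\epsilon - g_\epsilon(x;v)\big)_{\epsilon \in E_D}.
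\]
Then \(x + \sum_{t \in T_D} a_t v_t\) satisfies all conditions in \(\cE_D\).
\end{Lemma}

\begin{proof}
Apply \eqref{taylor} with \(T = T_D\). The terms in \(\cN_D\) vanish at \(x\). For
\(\epsilon \in \cE_D \setminus E_D\), the right side is therefore
\(g_\epsilon(x;v) = y_\epsilon\). For \(\epsilon \in E_D\), it is
\(g_\epsilon(x;v) + \sum_t g_{\epsilon t}(x;v)a_t = y_\epsilon\).
\end{proof}

\parag{Frames}\label{frames}
To obtain a dominant map from \parref{step}, the vectors \(v_t\) must move while
the conditions of degree \(0\) continue to hold. Let \(Q_D\) be the set of terms
\(q\) such that \(qt\) is a member of \(\cN_D\) of positive degree for some
\(t \in T_D\). Introduce a variable \(s\) and, separately for each \(D\),
variables \(w_q\) for \(q \in Q_D\). Set
\[
R_D := T_D \cup \{w_q : q \in Q_D\}
\quad\text{and}\quad
S := \{s\} \cup R_1 \cup \cdots \cup R_d.
\]
Two monomials in \(S \setminus \{s\}\) have the same \emph{type} if they have the
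same degree in each \(R_D\). For \(u = (u_\tau) \in V^S\) and a monomial
\(\kappa\), let \([\kappa]_i\) be the coefficient of \(\kappa\) in
\(g_i(\sum_{\tau \in S} \tau u_\tau)\). Call \(u\) a \emph{frame over}
\(y \in \Aff^c\) if the following hold, where \(\delta\) is the Kronecker symbol:
\begin{enumerate}
\item[(F1)] \([\mu']_i = 0\) whenever \(\mu'\) has the same type as \(\mu\) for
some \((i,\mu) \in \cE_0\);
\item[(F2)] \([s^{\deg\epsilon}\mu]_i = y_\epsilon\) for each condition
\(\epsilon = (i,\mu)\) of positive degree;
\item[(F3)] \([s^{D-1}\mu t]_i = \delta_{t,t_\epsilon}\) for
\(\epsilon = (i,\mu) \in E_D\) and \(t \in T_D\);
\item[(F4)] \([s^{\deg q - 1}\mu w_{q'}]_i = \delta_{q,q'}\) for
\(q = (i,\mu) \in Q_D\) and \(q' \in Q_D\).
\end{enumerate}

These concern distinct coefficients. Indeed, only the monomials in (F4) involve
both \(s\) and some \(w_q\). Those without \(s\) occur in (F1) and in (F3) for
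\(D = 1\), and only the latter involve \(T_1\). Finally, a condition involving
\(T_D\) and no \(T_{D'}\) with \(D' < D\) has degree at most \(D-2\), which
separates (F2) from (F3).

Let \(M(\dd)\) be the number of prescribed coefficients, and set
\(n(\dd) := 2M(\dd)\). Note that \(\#S \leq M(\dd)\), by (F2)--(F4).

\begin{Proposition}\label{parameterization}
Let \(Y \subseteq \Aff^c\) be a closed subvariety such that \(g^{-1}(Y)\) is
irreducible. If \(g\) has a frame over a point \(y_0 \in Y\), then there is a
dominant rational map \(Y \times \Aff^m \dashrightarrow g^{-1}(Y)\) over \(Y\) for
some \(m\).
\end{Proposition}

\begin{proof}
Let \(u\) be the frame and put \(x_0 := u_s\). Let \(A\) be the affine space with
coordinates \(z_{t,q}\), for \(1 \leq D \leq d\), \(t \in T_D\), and
\(q \in Q_D\). For \(t \in T_D\), set
\[
v_t(z) := u_t + \sum\nolimits_{q \in Q_D} z_{t,q}\,u_{w_q}.
\]
The polynomial \(g_i(x_0 + \sum_t t\,v_t(z))\) is obtained from
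\(g_i(\sum_\tau \tau u_\tau)\) by substituting \(s = 1\) and
\(w_q = \sum_{t \in T_D} z_{t,q}\,t\) for \(q \in Q_D\). The latter substitution
preserves types, so by (F1) the conditions in \(\cE_0\) hold for every \(v(z)\).

Starting from any \(x \in V\), apply \parref{step} with \(v = v(z)\) for
\(D = 1,\ldots,d\) in turn. On the open set
\(U \subseteq \Aff^c \times A \times V\) where the successive matrices are
invertible, this defines a morphism
\[
\rho \colon U \to V \quad\text{with}\quad g(\rho(y,z,x)) = y.
\]
If \(x\) already satisfies all conditions for \(y\) and \(v(z)\), then every
translation is zero and \(\rho(y,z,x) = x\). By (F2) and (F3), at \((y_0,0,x_0)\)
all conditions hold and every \(J_D\) is the identity, so this point lies in
\(U\).

Let \(\Sigma \subseteq A \times V\) be defined by \(g_\epsilon(x;v(z)) = 0\) for
all \(\epsilon \in \bigcup_D \cN_D\) of positive degree. It contains
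\((0,x_0)\), and the main point is that \(\Sigma \to V\) is smooth there. For
\(\epsilon = (i,\mu)\), the substitution above gives
\[
\frac{\partial g_\epsilon(x_0;v(z))}{\partial z_{t,q}}\bigg|_{z = 0} =
\begin{cases}
[s^{\deg\epsilon}(\mu/t)w_q]_i & \text{if } t \text{ divides } \mu, \\
0 & \text{otherwise.}
\end{cases}
\]
Group the rows \(\epsilon \in \cN_D\) and the columns
\((t,q) \in T_D \times Q_D\) of this Jacobian according to \(D\). It is block
triangular, since a term in \(\cN_D\) involves no \(T_{D'}\) with \(D' < D\). By
(F4), the entry of a diagonal block is \(1\) if \(\epsilon = qt\) and \(0\)
otherwise. Each column of such a block thus has at most one nonzero entry, and
each row has at least one. Hence the Jacobian has full row rank, which gives
smoothness.

Let \(\Sigma^\circ \subseteq \Sigma\) be the open neighbourhood of \((0,x_0)\) on
which \(\Sigma \to V\) is smooth and \((g(x),z,x) \in U\). Its image
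\(V^\circ \subseteq V\) is an open neighbourhood of \(x_0\), and
\(\rho(g(x),z,x) = x\) on \(\Sigma^\circ\). Therefore the image of
\(U \cap (Y \times A \times V)\) under \(\rho\) contains the nonempty open subset
\(V^\circ \cap g^{-1}(Y)\) of \(g^{-1}(Y)\).
\end{proof}

It remains to find frames. For general forms this is possible in any
characteristic:

\begin{Lemma}\label{frames-general}
If \(\dim V \geq n(\dd)\), then a general \(g\) has a frame over \(0\).
\end{Lemma}

\begin{proof}
Write the equations of a frame as \([\kappa]_i = b_{i,\kappa}\), and choose a
variable \(\tau(\kappa)\) dividing each \(\kappa\). Since
\(\dim V \geq \#S + M(\dd)\), there are coordinates on \(V\) which include the
elements of \(S\) and one further coordinate \(p_{i,\kappa}\) for each equation.
Let \(u^0_\tau\) be the basis vector dual to \(\tau\), and set
\[
g^0_i := \sum\nolimits_\kappa
\big(b_{i,\kappa}\,\kappa + p_{i,\kappa}\,\kappa/\tau(\kappa)\big).
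\]
Then \(u^0\) is a frame for \(g^0\). Moving \(u^0_{\tau(\kappa)}\) along the basis
vector dual to \(p_{i,\kappa}\) changes \([\kappa]_i\) with derivative \(1\) and
changes no other coefficient. So the scheme of pairs \((g,u)\), with \(u\) a frame
for \(g\), is smooth over the space of all \(g\) at \((g^0,u^0)\). In particular,
it dominates that space.
\end{proof}

\parag{Critical loci}\label{critical}
For a polynomial \(h\) on \(V\), let \(\Crit h\) be the zero locus of its
differential. Let \(\sigma(g)\) be the least codimension in \(V\) of
\(\Crit(\sum_i \lambda_i g_i)\), over all nontrivial linear combinations of forms
\(g_i\) of one common degree. The empty set has infinite codimension here.

In characteristic \(0\), frames exist whenever \(\sigma(g)\) is large. This is a
form of the universality theorems of Starr and of Kazhdan and Ziegler, and the
proof follows Erman and Riedl \cite[\S\S3--4]{ER}.

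\begin{Lemma}\label{frames-zero}
If \(\chr\kk = 0\) and \(\sigma(g) \geq n(\dd)\), then \(g\) has a frame over every
point of \(\Aff^c\).
\end{Lemma}

\begin{proof}
Put \(M := M(\dd)\). It suffices to show that the map
\(\Phi \colon V^S \to \Aff^M\) given by the prescribed coefficients is surjective.
Let \(P = \sum \lambda_{i,\kappa}[\kappa]_i\) be a nontrivial combination of its
components, and let \(P'\) be the part of this sum with the largest \(d_i\) that
occurs. For general \(a \in \kk^S\), the restriction of \(P'\) to the subspace
\(\{(a_\tau x)_\tau : x \in V\} \cong V\) is
\[
h = \sum\nolimits_i
\Big(\sum\nolimits_\kappa \lambda_{i,\kappa}\binom{d_i}{\kappa}\kappa(a)\Big)g_i.
\]
This is a nontrivial combination of forms of one degree, as the multinomial
coefficients are nonzero. The cone \(\Crit P'\) meets the subspace inside
\(\Crit h\), so \(\codim\Crit P' \geq \sigma(g) \geq 2M\). The same bound holds for
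\(P\): either \(P = P'\) is linear, or the points at infinity of \(\Crit P\) lie in
the projectivization of \(\Crit P'\).

Letting \(\lambda\) vary in \(\PP^{M-1}\) shows that \(\Phi\) is smooth outside a
set of codimension greater than \(M\). Hence \(\Phi^{-1}(0)\) has codimension
\(M\), so \(\Phi\) is flat at the origin and its image contains a neighbourhood of
\(0\). The components of \(\Phi\) are homogeneous of positive degree, so scaling
gives surjectivity.
\end{proof}

\begin{Theorem}\label{general}
A general complete intersection of multi-degree \(\dd\) in \(\PP^n\) is
unirational if \(n \geq n(\dd)\). If \(\chr\kk = 0\), then so is every
hypersurface \(X \subset \PP^n\) of degree \(d\) with
\(n - \dim\Sing X \geq n(d)\).
\end{Theorem}

\begin{proof}
In both cases the affine cone is irreducible. A frame over \(0\) exists by
\parref{frames-general} in the first case. In the second it exists by
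\parref{frames-zero}, since Euler's formula gives
\(\sigma(g) \geq n - \dim\Sing X\). Apply \parref{parameterization} with
\(Y = \{0\}\).
\end{proof}

\section{Arbitrary singularities}\label{section-singular}
This section drops all hypotheses on the equations. The first half works in any
characteristic and leads to \parref{bounded-base}. The second half returns to
characteristic \(0\) and proves \parref{lefschetz}.

\parag{Derived systems}\label{derived}
A \emph{system} \(\mathbf{F}\) is a finite list of forms on \(V\), possibly zero,
each with an assigned positive degree. Its zero set is the cone
\(\mathrm{V}(\mathbf{F}) \subseteq V\). Fix a member \(G\) of degree \(D\). Call a
tuple \(v = (v_1,\ldots,v_r)\) in \(V\) \emph{admissible} if
\[
G\Big(\sum\nolimits_i t_i v_i\Big) = t_1^D + \cdots + t_r^D
\quad\text{and}\quad
F\Big(\sum\nolimits_i t_i v_i\Big) = 0
\;\text{ for every other member } F.
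\]
The empty tuple is admissible. With the notation of \parref{terms}, the
\emph{derived system} \(\mathbf{F}'\) consists of the forms \(G_\mu(x;v)\) with
\(1 \leq |\mu| < D\), and the forms \(F_\mu(x;v)\) with \(0 \leq |\mu| < \deg F\)
for the other members \(F\). So \(G\) has been removed, and every
\(x \in \mathrm{V}(\mathbf{F}')\) satisfies
\begin{equation}\label{split}
G\Big(x + \sum\nolimits_i t_i v_i\Big) = G(x) + t_1^D + \cdots + t_r^D
\quad\text{and}\quad
F\Big(x + \sum\nolimits_i t_i v_i\Big) = 0.
\tag{$\diamond$}
\end{equation}

\begin{Lemma}\label{dichotomy}
There is an admissible tuple of length \(r \leq D\) such that, for each
unirational closed subvariety \(Z' \subseteq \mathrm{V}(\mathbf{F}')\), there is a
unirational closed subvariety \(Z \subseteq \mathrm{V}(\mathbf{F})\) with
\(\dim Z \geq \dim Z' - D\).
\end{Lemma}

\begin{proof}
Take an admissible tuple with \(r \leq D\) as large as possible. Suppose first
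that \(r < D\). If \(G\) did not vanish on the cone \(\mathrm{V}(\mathbf{F}')\),
there would be a point \(x\) in it with \(G(x) = 1\). By \eqref{split} and
homogeneity, \((v_1,\ldots,v_r,x)\) would be admissible, contrary to maximality.
So \(\mathrm{V}(\mathbf{F}') \subseteq \mathrm{V}(\mathbf{F})\), and \(Z = Z'\)
will do.

Suppose now that \(r = D\). Write \(D = qe\), where \(e\) is invertible in \(\kk\)
and \(q\) is a power of the characteristic, with \(q = 1\) in characteristic
\(0\). Choose distinct nonzero \(\alpha_1,\ldots,\alpha_e \in \kk\). Inverting a
Vandermonde matrix and extracting roots gives
\(\gamma_1,\ldots,\gamma_e \in \kk\) with
\(\sum_i \gamma_i^e\alpha_i^j = \delta_{j,1}/e\) for \(1 \leq j \leq e\). Then
\(\sum_i \gamma_i^e(1 + \alpha_i t)^e = \beta + t\) for some \(\beta \in \kk\). Set
\[
L(t) := \sum\nolimits_{i = 1}^e \gamma_i\big(1 + \alpha_i(t - \beta)\big)v_i.
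\]
By \eqref{split}, \(G(x + L(t)) = G(x) + t^q\) for \(x \in Z'\), and the other
members of \(\mathbf{F}\) vanish at \(x + L(t)\).

Let \(\varphi \colon \Aff^m \dashrightarrow Z'\) be dominant. After replacing the
coordinates of \(\Aff^m\) by their \(q\)-th powers, \(-G \circ \varphi = \psi^q\)
for a rational function \(\psi\). Let \(Z\) be the closure of the image of
\(\varphi + L(\psi)\). Then \(Z \subseteq \mathrm{V}(\mathbf{F})\), and the images
of \(Z\) and \(Z'\) in \(V/\langle v_1,\ldots,v_D\rangle\) have the same closure.
This gives the dimension estimate.
\end{proof}

Call a system \emph{\((D,N)\)-bounded}, for positive integers \(D\) and \(N\), if
its members have degree at most \(D\) and, for each \(i \geq 0\), at most
\(N(DN)^i\) of them have degree \(D-i\).

\begin{Proposition}\label{small-codimension}
The zero set of a \((D,N)\)-bounded system contains a unirational closed
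subvariety of codimension at most \(\frac{1}{4}(4DN)^{2^{D-1}}\) in \(V\).
\end{Proposition}

\begin{proof}
Induct on \(D\). If \(D = 1\), the zero set is a linear subspace of codimension at
most \(N\). Let \(D \geq 2\), and apply \parref{dichotomy} to the members of degree
\(D\) one after another. No new member of degree \(D\) is created. So after at most
\(N\) steps, involving at most \(DN\) vectors and losing at most \(DN\) dimensions,
all members have degree at most \(D-1\).

Each member of the final system is indexed by an original member and a monomial
in at most \(DN\) variables. The number of degree \(D-1-i\) is therefore at most
\[
\sum_{k = 0}^{i+1} N(DN)^{i+1-k}\binom{DN+k-1}{k}
\leq N(DN)^{i+1}\Big(1 - \frac{1}{DN}\Big)^{-DN}
\leq 4DN^2(DN)^i.
\]
So the final system is \((D-1,4DN^2)\)-bounded. Writing \(b := 4DN\), induction
gives a unirational subvariety of codimension at most
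\[
\frac{b}{4} + \frac{1}{4}\Big(\frac{D-1}{D}\,b^2\Big)^{2^{D-2}}
\leq \frac{b}{4} + \frac{D-1}{4D}\,b^{2^{D-1}}
\leq \frac{1}{4}\,b^{2^{D-1}}.
\qedhere
\]
\end{proof}

\begin{Theorem}\label{bounded-base}
Let \(X \subseteq \PP^n\) be the zero set of \(c\) forms of positive degree at
most \(d\), and set \(\Delta := (4cd)^{2^{d-1}}\). Then every point of \(X\) lies
on a unirational closed subvariety of \(X\) of dimension at least \(n - \Delta\).
If \(X\) is irreducible, then there is a dominant rational map
\(Y \times \PP^m \dashrightarrow X\) with \(\dim Y \leq \Delta\).
\end{Theorem}

\begin{proof}
Let \(g_1,\ldots,g_c\) be the equations, and let \(v \in V = \kk^{n+1}\) represent
the point. The coefficients of the \(g_i(x + tv)\) that have positive degree in
\(x\) form a \((d,c)\)-bounded system. Let \(Z_0\) be the subvariety of its zero
set given by \parref{small-codimension}. The closure of \(\kk Z_0 + \kk v\) is a
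unirational cone containing \(v\) on which every \(g_i\) vanishes. This proves the
first statement.

For the second, apply the first over an algebraic closure of \(\kk(X)\) to the
generic point of \(X\). The resulting parameterization is defined over the
function field of an affine variety \(T\), and gives a rational map
\(\varphi \colon T \times \PP^m \dashrightarrow X\). Let
\(\Gamma \subseteq T \times X\) be the closure of the image of
\((\mathrm{pr}_1,\varphi)\). It dominates \(X\), because the parameterized
subvariety contains the generic point. After shrinking \(T\), each fibre
\(\Gamma_t\) is the closure of the image of \(\varphi(t,-)\), and has a fixed
dimension \(z \geq n - \Delta\).

Choose \((t,x) \in \Gamma\) at which the fibre of \(\Gamma \to X\) has dimension
\(e := \dim T + z - \dim X\). Choose \(e\) functions on \(T\) that cut out \(t\) as
an isolated point of this fibre, and let \(Y \subseteq T\) be a component through
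\(t\) of their zero locus. Then \(\dim Y \geq \dim X - z\). The closure
\(\Gamma' \subseteq \Gamma\) of the image of \(Y \times \PP^m\) has dimension
\(\dim Y + z\), and it contains \((t,x)\) as an isolated point of a fibre over
\(X\). So \(\Gamma' \to X\) is generically finite onto its image. Therefore it is
dominant, and \(\dim Y = \dim X - z \leq \Delta\).
\end{proof}

In characteristic \(0\), the variety \(Y\) may be taken to be a linear section, at
the cost of the explicit bound. The input is the following consequence of
\cite[Theorem A]{AH}: for all \(d\) and \(\eta\) there is an \(A(d,\eta)\) such
that every form \(h\) of degree between \(2\) and \(d\) with
\(\codim\Crit h \leq \eta\) is a sum of at most \(A(d,\eta)\) products of two forms
of positive degree. The next statement is the usual regularization argument.

\begin{Lemma}\label{regularization}
Let \(\eta \colon \mathbf{N} \to \mathbf{N}\) be a function. There is a constant
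\(C\), depending only on \(d\) and \(\eta\), such that every form \(f\) of degree
\(d\) is a polynomial in forms \(g = (g_1,\ldots,g_c)\) of positive degree at most
\(d\), with \(c \leq C\) and \(\sigma(g) \geq \eta(c)\).
\end{Lemma}

\begin{proof}
Start with \(g = (f)\). If \(\sigma(g) < \eta(c)\), choose a combination \(h\)
witnessing this, and a form \(g_i\) that occurs in it. If \(h = 0\), which is
necessarily the case in degree \(1\), discard \(g_i\). Otherwise write \(h\) as a
sum of at most \(A(d,\eta(c))\) products, and replace \(g_i\) by their factors. In
both cases \(f\) remains a polynomial in the forms.

The sequence counting the forms of degrees \(d,d-1,\ldots,1\) decreases
lexicographically at each step, and each sequence has only finitely many possible
successors. By K\H{o}nig's lemma, only finitely many sequences can occur. So the
process ends with \(c\) bounded.
\end{proof}

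\begin{Lemma}\label{restriction}
For a general subspace \(W \subseteq V\) of given dimension,
\(\sigma(g|_W) \geq \min\{\sigma(g), \dim W\} - c\).
\end{Lemma}

\begin{proof}
Fix a degree, and write \(h_\lambda\) for the combinations of the forms of that
degree. Consider triples \(([\lambda],[x],W)\) with \(x \in W\) and
\(dh_\lambda(x)|_W = 0\). The pairs \(([\lambda],[x])\) with \(dh_\lambda(x) = 0\)
form a set of dimension at most \(c + \dim V - \sigma(g) - 2\), and each imposes
\(\dim V - \dim W\) conditions on \(W\). The other pairs form a set of dimension at
most \(c + \dim V - 2\), and each imposes at least \(\dim V - 1\) conditions, since
\(W\) must also lie in a hyperplane. So for general \(W\) and every
\(\lambda \neq 0\),
\[
\dim\Crit(h_\lambda|_W) \leq \max\{c + \dim W - \sigma(g) - 1,\; c\}.
\qedhere
\]
\end{proof}

\begin{Theorem}\label{lefschetz}
For each \(d\) there is an integer \(\ell(d)\) with the following property. Let
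\(\chr\kk = 0\), let \(X \subset \PP^n\) be an integral hypersurface of degree
\(d\), and let \(\Lambda \subseteq \PP^n\) be a general linear space of dimension
at least \(\ell(d)\). Then, for some \(m\), there are dominant rational maps
\[
(X \cap \Lambda) \times \PP^m \dashrightarrow X
\quad\text{and}\quad
X \times \PP^m \dashrightarrow X \cap \Lambda.
\]
\end{Theorem}

\begin{proof}
Set \(\eta(c) := c + \max n(\dd)\), the maximum being over multi-degrees of length
at most \(c\) with entries at most \(d\). Take \(C\) from \parref{regularization},
and put \(\ell(d) := \eta(C)\). Write the equation of \(X\) as
\(F(g_1,\ldots,g_c)\) accordingly. Let \(\widehat{X} \subset V\) be the cone over
\(X\), and let \(Y \subseteq \Aff^c\) be the closure of \(g(\widehat{X})\). Then
\(Y\) is irreducible and \(F\) vanishes on it, so \(\widehat{X} = g^{-1}(Y)\).

Write \(\Lambda = \PP W\). The cone \(\widehat{X} \cap W = (g|_W)^{-1}(Y)\) is
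irreducible by Bertini's theorem. By \parref{restriction} and
\parref{frames-zero}, both \(g\) and \(g|_W\) have a frame over every point of
\(Y\). In particular, both cones surject onto \(Y\). By \parref{parameterization},
both are also dominated by the product of \(Y\) with an affine space. Composing
these maps and projectivizing gives the result.
\end{proof}

\section{Dimension bounds}\label{section-bounds}
This section estimates the number \(n(d)\) of \parref{frames} for a single form of
degree \(d\). The result is \parref{estimate}.

\parag{Counting conditions}\label{counting}
Let \(h_{j,i}\) be the number of conditions in \(\cE_{d-j}\) of degree \(d-j-i\),
and put \(N_j := h_{j,0}\), so that \(N_j = \#T_{d-j}\) for \(j < d\). Then
\(h_{0,0} = 1\) and \(h_{0,i} = 0\) for \(i \geq 1\), and \parref{conditions} gives
\[
h_{j+1,0} = h_{j,1}
\quad\text{and}\quad
h_{j+1,i} = \sum_{k = 0}^{i+1} h_{j,i+1-k}\binom{N_j+k-1}{k}
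\quad\text{for } i \geq 1,
\]
where the binomial coefficient counts monomials of degree \(k\) in \(N_j\)
variables. This recursion does not involve \(d\), so it defines \(h_{j,i}\) for all
\(i,j \geq 0\). The first values are:
\[
\begin{array}{c|ccccccc}
j       & 0 & 1 & 2 & 3 & 4  & 5   & 6    \\ \hline
h_{j,0} & 1 & 0 & 1 & 1 & 3  & 8   & 55   \\
h_{j,1} & 0 & 1 & 1 & 3 & 8  & 55  & 864  \\
h_{j,2} & 0 & 1 & 1 & 4 & 13 & 136 & 4314
\end{array}
\]
In particular, \(T_{d-5} \cup \cdots \cup T_d\) has \(14\) elements. For
\(j \geq 6\), set \(B_j := 55^{3^{(j-6)/2}}\), so that
\(B_{j+1} = B_j^{\sqrt{3}}\).

\begin{Lemma}\label{growth}
For \(j \geq 6\) and \(i \geq 1\),
\[
N_j \leq B_j, \qquad
h_{j,i} \leq B_j^{\sqrt{3} + 2(i-1)/3}, \qquad
h_{j+1,i} \leq B_j^{i+2}.
\]
\end{Lemma}

\begin{proof}
Consider the first two inequalities for \(j = 6\). The table gives \(N_6 = 55\) and
\(h_{6,1} = 864 < 55^{\sqrt{3}}\). A condition in \(\cE_{d-6}\) of degree at most
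\(d-8\) lies in some \(\cN_D\) with \(D \geq d-5\), and dividing it by a variable
from \(T_D\) leaves a condition in \(\cE_{d-6}\). Thus
\(h_{6,i+1} \leq 14\,h_{6,i}\) for \(i \geq 1\), which suffices as
\(14 < 55^{2/3}\).

Now assume the first two inequalities for some \(j\), and write
\(B := B_j \geq 55\). The binomial coefficient in the recursion is at most
\(B^k\), and at most \(0.51B^k\) when \(k \geq 2\). So for \(i \geq 1\),
\[
h_{j+1,i}
\leq 0.51B^{i+2} + \sum_{k = 0}^i B^{\sqrt{3} + i - (i-k)/3}
\leq B^{i+2}\Big(0.51 + \frac{55^{\sqrt{3}-2}}{1 - 55^{-1/3}}\Big)
\leq B^{i+2},
\]
the fraction being less than \(0.47\). This is the third inequality. It implies the
second for \(j+1\), because \(i + 2 \leq \sqrt{3}\,(\sqrt{3} + 2(i-1)/3)\). Finally,
\(N_{j+1} = h_{j,1} \leq B_{j+1}\).
\end{proof}

The sets of variables in a frame may now be bounded. Put
\[
\theta := \log_2 B_d = \frac{\log_2 55}{27}\,3^{d/2} < 0.2142 \cdot 3^{d/2}
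\quad\text{and}\quad
\omega_D := (D-1)\,3^{-D/2},
\]
so that \(B_{d-D}^{D-1} = 2^{\theta\omega_D}\) and
\(\omega_2 < \omega_3 > \omega_4 > \omega_5 > \cdots\).

\begin{Lemma}\label{variables}
Let \(d \geq 12\), and let \(r_k\) be the number of variables in
\(\bigcup_{D \geq \max\{k,2\}} R_D\). Then
\[
r_k \leq 3d \cdot 2^{\theta\omega_{\max\{k,3\}}} \;\text{ for } 1 \leq k \leq d-6,
\quad\text{and}\quad
r_k \leq 2^{d+14} \;\text{ for } d-5 \leq k \leq d.
\]
\end{Lemma}

\begin{proof}
For \(D \geq d-5\), the elements of \(Q_D\) are given by distinct monomials of
degree at most \(d-2\) in \(14\) variables. So
\(r_{d-5} \leq 14 + 6\binom{d+12}{14} \leq 2^{d+14}\), which gives the second
bound.

Let \(3 \leq D \leq d-6\), and put \(j := d-D\) and \(B := B_j\). An element of
\(Q_D\) is either of the form \(\epsilon t\) with \(\epsilon \in E_D\) and
\(t \in T_D\), or a condition in \(\cE_{D-1}\) of degree at least \(2\). By
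\parref{growth}, which also gives \(h_{j+1,0} \leq B^2\),
\[
\#R_D \leq B + B^2 + \sum\nolimits_{i = 0}^{D-3} B^{i+2}
\leq 3B^{D-1} = 3 \cdot 2^{\theta\omega_D}.
\]
The resulting bound also holds for \(D = 2\), since \(Q_2 = \varnothing\). Sum over
\(D\), and note that \(2^{d+14} \leq 55^{d-7} = 2^{\theta\omega_{d-6}}\) for
\(d \geq 12\).
\end{proof}

\begin{Theorem}\label{estimate}
For \(d \geq 12\),
\[
\log_2 n(d) \leq 0.494 \cdot 3^{d/2} + (d-6)\log_2(3d) + 6d + 87.
\]
In particular, \(n(d) \leq 2^{3^{d/2}/2}\) for \(d \geq 20\).
\end{Theorem}

\begin{proof}
For each \(D\), a condition in \(\cE_0\) is the product of a member of \(\cE_D\),
which has degree at most \(D\), with a monomial in \(T_2 \cup \cdots \cup T_D\).
Hence a monomial in (F1) does not involve \(R_1\), and has degree at most \(D\) in
\(R_2 \cup \cdots \cup R_D\). List its \(d\) variables, with multiplicity, in order
of increasing \(D\). The \(k\)-th then lies in some \(R_D\) with
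\(D \geq \max\{k,2\}\). By \parref{variables}, the number of coefficients in (F1)
is at most
\[
r_1 \cdots r_d \leq (3d)^{d-6} \cdot 2^{6(d+14)} \cdot 2^{\theta\Omega},
\quad\text{where}\quad
\Omega := 2\omega_3 + \sum_{D \geq 3}\omega_D
= \frac{4}{3\sqrt{3}} + \frac{1}{(\sqrt{3}-1)^2} - \frac{1}{3}.
\]
Here \(2.302 < \Omega < 2.303\), so \(\theta\Omega < 0.494 \cdot 3^{d/2}\).

Each of (F2) and (F3) prescribes at most
\(dB_{d-1}^2 = d \cdot 2^{2\theta/\sqrt{3}}\) coefficients, and (F4) prescribes at
most \(r_2^2 \leq (3d)^2 \cdot 2^{2\theta\omega_3}\). These numbers are smaller
than the bound for (F1). So \(n(d) = 2M(d)\) is at most \(8\) times that bound,
which is the first claim.

For the second, it suffices to show that
\((d-6)\log_2(3d) + 6d + 87 \leq 0.006 \cdot 3^{d/2}\) for \(d \geq 20\). At
\(d = 20\), the left side is less than \(290\) and the right side is more than
\(354\). From there on, increasing \(d\) by \(1\) multiplies the right side by
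\(\sqrt{3}\) and the left side by less.
\end{proof}

\end{document}
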